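\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cor}{\mathcal C}

\title{Slowly Mixing Quadratic Maps\\ with Prescribed Rates of Decay of Correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the absolutely continuous invariant probability of a real quadratic map can mix at any prescribed polynomial or stretched exponential rate and no faster, and that it can mix arbitrarily slowly. For some of these maps the Birkhoff sums of the observable $x$ have no non-degenerate limit law, so the central limit theorem fails. Parameters of each kind accumulate at every topologically mixing parameter.
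\end{abstract}

\section{Introduction}

This paper asks how slowly a real quadratic map can mix, and whether it must obey the central limit theorem. The usual source of slow mixing and of anomalous limit laws is an \emph{indifferent} fixed point, whereas a quadratic map with an absolutely continuous invariant probability has only \emph{hyperbolic} periodic points. We prove that every polynomial rate occurs nevertheless. The indifferent point is replaced by infinitely many narrow channels, each fed by the critical point, whose sizes and crossing times can be chosen separately.

Section~\ref{sec:maps} fixes the setting, Section~\ref{sec:results} states the theorems, and Section~\ref{sec:lit} compares them with earlier work. In Section~\ref{sec:overview} we reduce the theorems to a few technical statements. These are proved in Section~\ref{sec:induced}, which builds the induced maps, and in Section~\ref{sec:stat}, which estimates their return times.

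\subsection{Quadratic Maps}\label{sec:maps}

For $c\in[-2,-1)$ let
\[
f(x)=f_c(x)=x^2+c,\qquad I=[c,c^2+c],\qquad q=\tfrac12\bigl(1-\sqrt{1-4c}\bigr).
\]
Then $f(I)=I$, and $q$ is a fixed point with multiplier $2q<-1$. We write the subscript $c$ only when it is needed. Let $\mathcal T$ be the set of parameters for which $f:I\to I$ is topologically mixing. Let $\mathcal A$ be the set of those for which $f$ has a mixing absolutely continuous invariant probability $\mu$. There is at most one absolutely continuous invariant probability \cite{BL91}. For $c\in\mathcal A$ we put
\[
\Cor_n(\varphi,\psi)=\Bigl|\int\varphi\,\psi\circ f^n\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\Bigr|,
\qquad
\Cor_n(\varphi)=\sup_{\|\psi\|_\infty\le1}\Cor_n(\varphi,\psi).
\]
We call a H\"older function $\varphi:I\to\mathbb R$ \emph{unbalanced} if $\varphi(q)\ne\int\varphi\,d\mu$.

\begin{rem}
The unbalanced observables form the complement of a hyperplane. The observable $\varphi(x)=x$ is always one of them. Indeed, its mean $\bar x$ satisfies $\bar x=\int x^2d\mu+c>\bar x^2+c$ by invariance, so $\bar x\neq q$.
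\end{rem}

\begin{rem}[Notation]
The Lebesgue measure of a set $A$ is $|A|$. We write $a\lesssim b$ if $a/b$ is bounded above, and $a\approx b$ if $a\lesssim b\lesssim a$. The symbols $O_P$ and $o_P$ denote bounds in probability. The \emph{distortion} of a diffeomorphism $h$ is $\sup|h'|/\inf|h'|$.
\end{rem}

\subsection{Statement of Results}\label{sec:results}

We say that a property holds for a \emph{dense set of mixing parameters} if it holds on a subset of $\mathcal A$ whose closure contains $\mathcal T$. Our main result realises every power as an optimal rate of mixing.

\begin{thm}\label{thm:poly}
For every $\gamma>0$ there is a dense set $\mathcal A_\gamma$ of mixing parameters for which:
\begin{enumerate}
\item $\Cor_n(\varphi)=O(n^{-\gamma})$ for every H\"older $\varphi$;
\item $\limsup_n n^\gamma\Cor_n(\varphi)>0$ for every unbalanced $\varphi$;
\item there is an interval $Y$ with $\mu(Y)>0$ such that $\limsup_n n^\gamma\Cor_n(\varphi,\psi)>0$ for all Lipschitz $\varphi,\psi$ which are supported in $Y$ and have non-zero means.
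\end{enumerate}
\end{thm}

By the last item, the exponent cannot be improved even for $C^\infty$ observables. The same construction gives rates on either side of the polynomial range.

\begin{thm}\label{thm:stretched}
For every $\beta\in(0,1)$ there is a dense set of mixing parameters for which
\[
\liminf_{n\to\infty}n^{-\beta}|\log\Cor_n(\varphi)|
\]
is positive for every H\"older $\varphi$ and finite for every unbalanced $\varphi$.
\end{thm}

\begin{thm}\label{thm:slow}
For every sequence of positive numbers $\rho_n\to0$ there is a dense set of mixing parameters for which every unbalanced $\varphi$ satisfies $\Cor_n(\varphi)\ge\rho_n$ for \emph{all} large $n$, and $\Cor_n(\varphi,\varphi)\ge\rho_n$ for infinitely many $n$.
\end{thm}

Our last theorem describes the sums $S_n\varphi=\sum_{i<n}\varphi\circ f^i$, regarded as random variables on $(I,\mu)$.

\begin{thm}\label{thm:limit}
Let $c\in\mathcal A_\gamma$, and let $\varphi$ be H\"older with $\int\varphi\,d\mu=0$ and $\varphi(q)\ne0$.
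\begin{enumerate}
\item If $\gamma>1$, then $S_n\varphi/\sqrt n$ converges in law to a centred Gaussian.
\item If $\gamma=1$, then $S_n\varphi/B_n$ converges in law to $\mathcal N(0,1)$ for a sequence with $B_n/\sqrt n\to\infty$.
\item If $\gamma<1$, then $S_n\varphi/\sqrt n$ is not tight. Moreover, there are no sequences $A_n\in\mathbb R$ and $B_n\to\infty$ for which $(S_n\varphi-A_n)/B_n$ converges in law to a non-constant limit.
\end{enumerate}
\end{thm}

\begin{rem}
For intermittent maps the limit law is decided by the values of the observable at the indifferent fixed points, see \cite{CLM23}. Here the hyperbolic point $q$ takes that role. The threshold $\gamma=1$ is the same, but below it intermittent maps have stable laws while our maps have no limit law.
\end{rem}

\begin{rem}
The lower bounds in Theorems~\ref{thm:poly} and~\ref{thm:stretched} hold along a sparse sequence of times. This suffices for optimality of the rates. We do not decide whether a quadratic map can satisfy $\Cor_n(\varphi)\approx n^{-\gamma}$ at all times.
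\end{rem}

\subsection{Examples and Literature Review}\label{sec:lit}

The classical examples of mixing quadratic maps are the Collet--Eckmann maps, for which $D_n=|(f^n)'(c)|$ grows exponentially. Keller and Nowicki \cite{KN92} and, for a subclass, Young \cite{You92} proved exponential mixing and the central limit theorem for them. Nowicki and Sands \cite{NS98} showed that exponential mixing in turn forces the Collet--Eckmann condition. Almost every non-hyperbolic parameter satisfies this condition \cite{AM05}, so parameters such as ours must form a null set.

Beyond this class, Bruin, Luzzatto and van Strien \cite{BLS03} obtained polynomial and stretched exponential \emph{upper} bounds from the growth of $D_n$. Luzzatto's survey \cite{Luz03} asks what determines the rate of mixing, and notes that most known estimates are only upper bounds. Rivera-Letelier and Shen \cite{RS14} then proved that $D_n\to\infty$ already gives super-polynomial mixing and the central limit theorem. Thus the polynomial bounds of \cite{BLS03} are never attained. This left open whether polynomial rates occur at all for quadratic maps, and whether the central limit theorem can fail. We know of no earlier example, among smooth interval maps with non-flat critical points, in which mixing was shown not to be super-polynomial.

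Polynomial lower bounds are known in other settings, such as maps with indifferent points and billiards \cite{Sar02,Gou04,BMT21}. Very slow recurrence has been produced with indifferent points of low regularity \cite{Hol05} and with flat critical points \cite{Zwe04}. These features are absent from the maps considered here.

Our method has a parallel in work of Coates, Luzzatto and Muhammad \cite{CLM23}. They treat critical points which feed slow regions by writing the return map as a composition of two passages, and by estimating the two passage times separately. We apply a similar \emph{double inducing} to the passage through a channel near a saddle-node bifurcation, followed by the return from it. The critical point sends a definite proportion of the incoming mass through the whole channel.

Several ingredients are borrowed. Nested choices of parameters with ever deeper traps go back to Johnson \cite{Joh87} and to Hofbauer and Keller \cite{HK90}, and Bruin \cite{Bru94} used almost saddle-node bifurcations in this way. See \cite{Thu01,HY02,DK21,DT23} for related perturbations. Those works concern the existence of physical measures and their dependence on the parameter. Inducing away from the critical orbit is as in Martens \cite{Mar92}, and our pairs $V\subset\widehat V$ are modelled on the nice couples used in \cite{RS14}. What we add is a pair of matching upper and lower bounds for the effect of one channel, with constants that do not deteriorate along the induction.

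\section{Overview of the proof}\label{sec:overview}

The argument has three steps, presented in the next three subsections. In each we state what is needed from Sections~\ref{sec:induced} and~\ref{sec:stat} and draw the consequences.

\subsection{The induced map}

Let $\sigma(x)=-\sqrt{x-c}$ be the inverse branch of $f$ which fixes $q$, and put
\[
\Gamma=\{q\}\cup\{\sigma^i(0),\ \sigma^i(-q):i\ge0\}.
\]
We will steer the critical orbit along $\Gamma$ and induce on an interval $Y$ away from it. For $x\in I$ write $\tau(x)=\min\{n\ge1:f^n(x)\in Y\}$. We abbreviate $|\{x\in Y:\tau(x)>n\}|$ to $|\tau>n|$, and similarly for other functions on $Y$.

We need a compact interval $\Omega\subset(-2,-1)$, an open interval $\widehat Y$, and open intervals $Y=Y_c$, such that the following conditions hold for all $c\in\Omega$.
\begin{description}
\item[(A0)] We have $c^2+c>-q$ and $\overline Y\subset\widehat Y$. The closure of $\widehat Y$ lies in the interior of $I$ and misses $\Gamma$.
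\item[(A1)] The endpoints of $Y$ move continuously with $c$. Their forward orbits form a finite set which also moves continuously, and which misses $Y\cup\{0\}$.
\item[(A2)] The finite values of $\tau$ on $Y$ have greatest common divisor $1$.
\end{description}
Let $\mathcal P$ be the set of parameters in the interior of $\Omega$ for which the orbit of $0$ misses the closure of $\widehat Y$ and lands on $q$.

\begin{prop}\label{prop:induced}
Every neighbourhood of a point of $\mathcal T$ contains an interval $\Omega$ for which (A0)--(A2) can be satisfied with $\mathcal P\neq\emptyset$.

Suppose that $c\in\Omega$, that the orbit of $0$ misses $\widehat Y$, and that $\tau<\infty$ almost everywhere on $Y$. Then $F=f^\tau:Y\to Y$ is a full branch Gibbs--Markov map. More precisely, its branches are diffeomorphisms onto $Y$, some iterate of $F$ is uniformly expanding, and for $x,y$ in one branch and $0\le i<\tau(x)$,
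\begin{equation}\label{eq:GM}
\Bigl|\log\frac{F'(x)}{F'(y)}\Bigr|+|f^i(x)-f^i(y)|\lesssim|F(x)-F(y)|.
\end{equation}
\end{prop}

Such a map $F$ has a mixing invariant probability $\hat\mu$ with Lipschitz density bounded away from zero. If $\bar\tau=\int\tau\,d\hat\mu$ is finite, then (A2) and \cite{You99} give $c\in\mathcal A$, with
\begin{equation}\label{eq:mu}
\int\psi\,d\mu=\frac1{\bar\tau}\int_Y\sum_{i<\tau}\psi\circ f^i\,d\hat\mu.
\end{equation}
In particular $\mu|_Y=\hat\mu/\bar\tau$. By \eqref{eq:GM}, H\"older observables lift to H\"older observables on the tower over $F$, so the following known results apply.
\begin{description}
\item[(R1)] If $|\tau>n|\lesssim n^{-1-\gamma}$, then $\Cor_n(\varphi)=O(n^{-\gamma})$ for H\"older $\varphi$. If also $\gamma>1$, the central limit theorem holds \cite{You99}.
\item[(R2)] If $|\tau>n|\lesssim n^{-1-\gamma}$ and $\varphi,\psi$ are Lipschitz and supported in $Y$, then by \cite{Gou04}
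\[
\Cor_n(\varphi,\psi)=\Bigl|\int\varphi\,d\mu\int\psi\,d\mu\Bigr|\sum_{i>n}\mu(Y\cap\{\tau>i\})+o(n^{-\gamma}).
\]
\item[(R3)] If $|\tau>n|\lesssim e^{-an^\beta}$ with $a>0$ and $\beta\in(0,1)$, then every H\"older $\varphi$ satisfies $\Cor_n(\varphi)=O(e^{-a'n^\beta})$ for some $a'>0$ \cite{KKM19}.
\end{description}

\subsection{Return time estimates}

The second step prescribes the distribution of $\tau$. The excursions which last about $N$ steps and stay mostly near $q$ start in the set
\[
E(N,\delta)=\Bigl\{x\in Y:\ N\le\tau(x)<(1+\delta)N,\ \ \sum_{i<\tau(x)}|f^i(x)-q|<\delta N\Bigr\}.
\]
Fix $\eta\in(0,1)$. We call $\Theta:(0,1)\to(0,\infty)$ \emph{admissible} if $\Theta(\eps)/|\log\eps|^{1/\eta}\to\infty$ as $\eps\to0$. The next statement is the core of the paper. In it, the $k$-th channel is entered with probability about $\eps_k$ and takes $N_k$ steps to cross.

\begin{prop}\label{prop:main}
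Let $\Omega$ be as in Proposition~\ref{prop:induced}. Let $\Theta_1,\Theta_2,\dots$ be admissible and let $n_1,n_2,\dots$ be positive integers. Then there are a parameter $c\in\Omega$ for which the orbit of $0$ misses $\widehat Y$, numbers $\eps_k\in(0,\frac12]$, and integers $N_k\ge n_k$, such that with $M_k=\lceil|\log\eps_k|^{1/\eta}\rceil$ and $E_k=E(N_k,1/k)$,
\begin{gather}
\eps_{k+1}\le\eps_k/2,\qquad \Theta_k(\eps_k)\le N_k\le2\Theta_k(\eps_k),\qquad M_k\le N_k/k,\label{eq:scales}\\
|\tau>n|\lesssim e^{-n^\eta}+\sum_k\eps_k^{\max\{1,\,n/(4N_k)\}},\label{eq:tail}\\
|\tau>M_k|\lesssim\eps_k,\qquad |E_k|\ge\eps_k.\label{eq:match}
\end{gather}
\end{prop}

The matching bounds \eqref{eq:match} give lower bounds on correlations.

\begin{lem}\label{lem:lower}
Let $c$ be as in Proposition~\ref{prop:main}, with $\bar\tau<\infty$, and let $\varphi$ be unbalanced. There is $b>0$ such that for all large $k$,
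\[
\Cor_n(\varphi)\ge b\eps_kN_k\ \text{ for all } n\le bN_k,
\qquad
\frac1n\sum_{i<n}\Cor_i(\varphi,\varphi)\ge b\eps_kN_k\ \text{ for } n=\lfloor N_k/2\rfloor.
\]
\end{lem}

We prove Proposition~\ref{prop:main} in Section~\ref{sec:choice} and Lemma~\ref{lem:lower} in Section~\ref{sec:obs}. The first three theorems follow by choosing the functions $\Theta_k$. In each case density comes from the freedom to place $\Omega$ near any point of $\mathcal T$.

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Let $\mathcal A_\gamma$ consist of the parameters obtained with $\eta=\frac12$ and $\Theta_k(\eps)=\eps^{-1/(1+\gamma)}$. Then $\eps_k\approx N_k^{-1-\gamma}$. In \eqref{eq:tail}, the indices with $n\le8N_k$ have $\eps_k\lesssim n^{-1-\gamma}$. As $\eps_k$ decreases geometrically, they contribute $O(n^{-1-\gamma})$ in total. For the other indices $t=n/(4N_k)>2$, and
\[
\eps_k^{t}\le\eps_k^{3/2}\,2^{3/2-t}\lesssim\eps_k^{1/2}(N_kt)^{-1-\gamma}\lesssim\eps_k^{1/2}n^{-1-\gamma}.
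\]
Hence $|\tau>n|\lesssim n^{-1-\gamma}$, so $c\in\mathcal A$ and (R1) gives item 1. Since $\eps_kN_k\approx N_k^{-\gamma}$, Lemma~\ref{lem:lower} with $n=\lfloor bN_k\rfloor$ gives item 2. For $n=\lfloor N_k/2\rfloor$ the sum in (R2) is $\gtrsim\eps_kN_k$ by \eqref{eq:match}, which gives item 3.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stretched}]
Take $\eta\in(\beta,1)$ and $\Theta_k(\eps)=|\log\eps|^{1/\beta}$, so that $(N_k/2)^\beta\le|\log\eps_k|\le N_k^\beta$. Since $\max\{1,t\}\ge(1+t^\beta)/2$, the $k$-th term in \eqref{eq:tail} is at most $\eps_k^{1/2}e^{-(n/8)^\beta/2}$. So (R3) applies and the lower limit is positive. For unbalanced $\varphi$ and $n=\lfloor bN_k\rfloor$, Lemma~\ref{lem:lower} gives $\Cor_n(\varphi)\ge be^{-N_k^\beta}$, so the lower limit is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
After enlarging $(\rho_n)_{n\ge0}$ we may assume that it is non-increasing. Its means $\bar\rho_n=\frac1n\sum_{i<n}\rho_i$ then tend to zero and satisfy $\bar\rho_n\ge\rho_n$. Choose $n_k$ so that $\bar\rho_n\le4^{-k}$ for $n\ge n_k/k$. Take $\eta=\frac12$ and $\Theta_k(\eps)=2^{-k}/\eps$. Summing \eqref{eq:tail} over $n$ gives $\bar\tau\lesssim1+\sum_k\eps_kN_k<\infty$, so $c\in\mathcal A$.

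Given a large $n$, let $k$ be the least index with $n\le bN_k$. Then $k$ is large and $n>bN_{k-1}\ge n_{k-1}/(k-1)$. By Lemma~\ref{lem:lower},
\[
\rho_n\le4^{1-k}\le b2^{-k}\le\Cor_n(\varphi).
\]
If $\Cor_i(\varphi,\varphi)<\rho_i$ for all large $i$, then $\Cor_i(\varphi,\varphi)\lesssim\rho_i$ for all $i$. The second bound in the lemma then gives $2^{-k}\lesssim4^{-k}$, which is false.
\end{proof}

\subsection{Distribution of induced observables}

For $\Psi:Y\to\mathbb R$ write $\Psi_j=\sum_{i<j}\Psi\circ F^i$. The third step uses the following standard maximal inequality, proved in Section~\ref{sec:obs}.

\begin{lem}\label{lem:max}
Let $F$ be as in Proposition~\ref{prop:induced}, with $\bar\tau<\infty$, and let $\alpha\in(0,1]$ and $s\in(1,2]$. Suppose that $|\Psi|\le K\tau$, and that $|\Psi(x)-\Psi(y)|\le K\tau(x)|F(x)-F(y)|^\alpha$ on each branch. Then
\[
\Bigl\|\max_{j\le n}\Bigl|\Psi_j-j\int\Psi\,d\hat\mu\Bigr|\Bigr\|_{L^s(\hat\mu)}\le Cn^{1/s}\bigl(1+\|\Psi\|_{L^s(\hat\mu)}\bigr),
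\]
where $C$ depends only on $F$, $K$, $\alpha$ and $s$.
\end{lem}

We also quote two theorems.
\begin{description}
\item[(R4)] Let $\varphi$ be bounded and $B_n\to\infty$. Then $(S_n\varphi-A_n)/B_n$ converges in law under $\mu$ if and only if it does so under $\hat\mu$, and the limits agree \cite{Eag76,Zwe07}.
\item[(R5)] Let $\Psi\notin L^2(\hat\mu)$ be as in Lemma~\ref{lem:max}. Then $(\Psi_n-A_n)/B_n$ converges to a given non-degenerate law if and only if the same holds for sums of independent copies of $\Psi$ \cite{Gou10}.
\end{description}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Item 1 is part of (R1). For the other items we normalise $\varphi(q)=1$ and, by (R4), work with $\hat\mu$. The induced observable $\Phi=\sum_{i<\tau}\varphi\circ f^i$ has mean zero, and it satisfies the hypotheses of Lemma~\ref{lem:max} by \eqref{eq:GM}. Continuity of $\varphi$ at $q$ gives
\begin{equation}\label{eq:PhiE}
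\Phi=(1+o(1))N_k\quad\text{uniformly on }E_k.
\end{equation}
Let $J=\max\{j:\tau_j\le n\}$. For $t\le n$ the event $n-\tau_J\ge t$ is contained in $f^{-(n-t)}\{x\in I:\tau(x)>t\}$. Its probability is therefore at most $\bar\tau\mu\{x\in I:\tau(x)>t\}$, which tends to zero as $t\to\infty$. Hence
\begin{equation}\label{eq:lap}
n-\tau_J=O_P(1),\qquad S_n\varphi=\Phi_J+O_P(1).
\end{equation}

\emph{The case $\gamma=1$.} By \eqref{eq:PhiE} we have $\int_{E_k}\Phi^2d\hat\mu\gtrsim\eps_kN_k^2\ge1$, while $\hat\mu(E_k)\to0$. So $\Phi\notin L^2$. On the other hand $t^2\hat\mu(|\Phi|>t)$ is bounded, and is therefore $o(\int_{|\Phi|\le t}\Phi^2d\hat\mu)$. This is L\'evy's criterion for the domain of attraction of the normal law. By (R5), $\Phi_n/B_n'\to\mathcal N(0,1)$ for a sequence with $B'_n/\sqrt n\to\infty$.

Lemma~\ref{lem:max} for $\tau$ with $s=\frac32$, together with \eqref{eq:lap}, gives $J-n/\bar\tau=O_P(n^{2/3})$. The same lemma for $\Phi$, and invariance of $\hat\mu$, then give $\Phi_J-\Phi_{\lfloor n/\bar\tau\rfloor}=O_P(n^{4/9})$. Item 2 follows with $B_n=B'_{\lfloor n/\bar\tau\rfloor}$.

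\emph{The case $\gamma<1$.} Fix a small $t>0$. We let $k\to\infty$, drop the index from $\eps_k,N_k,M_k$, and take $n=\lfloor t/\eps\rfloor\approx N^{1+\gamma}$. Put $\Phi'=\Phi1_{\{\tau\le M\}}$ and $\Phi''=\Phi-\Phi'$. By \eqref{eq:match} and the polynomial tail bound,
\[
\Bigl|\int\Phi'd\hat\mu\Bigr|=\Bigl|\int\Phi''d\hat\mu\Bigr|\lesssim N\hat\mu(\tau>M)+\int_{\tau>N}\tau\,d\hat\mu\lesssim\eps N.
\]
Since $M\approx(\log N)^2$, we have $M\sqrt n=o(N)$. Also $J=n/\bar\tau+o_P(n)$ by the ergodic theorem. Lemma~\ref{lem:max} with $s=2$ now gives $\Phi'_J=a_k+o_P(N)$, where $a_k=(n/\bar\tau)\int\Phi'd\hat\mu$. Thus
\[
X_k:=(S_n\varphi-a_k)/N=\Phi''_J/N+o_P(1).
\]

Call an index $i<n$ \emph{long} if $\tau\circ F^i>M$. By \eqref{eq:match}, there is no long index with probability at least $1-C_1t$, where $C_1$ does not depend on $t$. On this event $X_k=o_P(1)$.

Since $\{\tau>M\}$ is a union of branches, bounded distortion shows that two given indices are both long with probability $O(\eps^2)$. Consider the event that exactly one index $i$ is long, and that it satisfies $i<n/(2\bar\tau)$ and $F^i(x)\in E_k$. By \eqref{eq:match} its probability is at least $t/C_2-C_2t^2$ for large $k$, with $C_2$ independent of $t$. This is positive for small $t$. On this event $X_k=1+o_P(1)$ by \eqref{eq:PhiE}.

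So $X_k$ keeps a definite mass near each of $0$ and $1$. If $B_n/N\to0$ along a subsequence, then $(S_n\varphi-A_n)/B_n$ is not tight. This applies to $B_n=\sqrt n$, and the conclusion passes to $\mu$ because $\mu\ge\hat\mu/\bar\tau$.

Suppose now that $(S_n\varphi-A_n)/B_n$ converges in law. Then $B_n\gtrsim N$. The first event shows that this variable is within $o(1)$ of the constant $(a_k-A_n)/B_n$ with probability at least $1-C_1t-o(1)$. The constants are bounded by tightness, so the limit has an atom of mass at least $1-C_1t$. Letting $t\to0$ shows that the limit is constant.
\end{proof}

\section{The Induced Maps}\label{sec:induced}

We first prove Proposition~\ref{prop:induced}, and then construct one channel together with its doubly induced map. We use the following facts about quadratic maps, for which see \cite{MS93}.
\begin{itemize}
\item There are no wandering intervals, and a non-repelling cycle has $0$ in its immediate basin.
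\item (Ma\~n\'e) If all cycles are repelling, then $f$ is uniformly expanding along orbit segments which avoid a given neighbourhood of $0$.
\item (Koebe) Let $f^n$ map an interval diffeomorphically onto $\widehat W$, and let $W\subset\widehat W$ be an interval such that both components of $\widehat W\setminus W$ have length at least $d|W|$. On the preimage of $W$ the distortion of $f^n$ is at most $(1+1/d)^2$, and $\log|(f^n)'|$ is a Lipschitz function of the image point, with constant depending only on $d|W|$.
\end{itemize}

\subsection{Topological Construction}\label{sec:top}

The map $\sigma:I\to[c,0]$ is decreasing. It has no orbit of period two, since the two points of the $2$-cycle of $f$ have product $c+1<0$. Hence $\sigma^i\to q$ uniformly on $I$. As $\sigma'(q)\in(-1,0)$, the convergence is exponential and locally uniform in $c$. The $\sigma$-orbit of any point other than $q$ alternates between the two sides of $q$.

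\begin{lem}\label{lem:exact}
Suppose that $c^2+c>-q$ and that the orbit of $0$ lands on $q$. Then all cycles are repelling, and every non-degenerate subinterval of $I$ has an iterate equal to $I$.
\end{lem}

\begin{proof}
The point $0$ lies in no basin, so all cycles are repelling. As there are no wandering intervals, every interval has an iterate containing $0$, and a later one containing $q$. The latter contains $\sigma^i([q,0])$ for some $i$. A further iterate therefore contains $f^3([q,0])=[c,f^3(0)]$. Since $f^2(0)>-q$, this interval has $q$ in its interior, so it contains $\sigma^i(I)$ for large $i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:induced}]
Let $c\in\mathcal T$. Then $c^2+c>-q$, since otherwise $f$ would interchange the two sides of $q$. By density of hyperbolicity \cite{GS97,Lyu97}, there is $c'$ arbitrarily close to $c$ with an attracting cycle, of period $n$ say. At $c'$ the interval between $0$ and $f^n(0)$ lies in the basin, so it contains no iterated preimage of $q$. At $c$ this interval is non-degenerate and, by mixing, contains a solution of $f^k(x)=q$ for some $k$. As long as the orbit of $0$ misses $q$, the real solutions of this equation are simple, move continuously, and cannot cross $0$ or $f^n(0)$. So the orbit of $0$ lands on $q$ for some $c_0$ between $c$ and $c'$. Clearly $c_0\neq-2$.

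At $c_0$, the union of $\Gamma$ and the orbit of $0$ is compact and countable. Choose $\widehat Y$ whose closure misses this set and lies in the interior of $I$. Let $O$ be the $2$-cycle. By Lemma~\ref{lem:exact}, for large $n$ some component $Y$ of $\mathbb R\setminus f^{-n}(O)$ has closure in $\widehat Y$. The finite set $f^{-n}(O)$ is forward invariant and does not contain $0$, so it moves continuously with the parameter. This gives (A0) and (A1) near $c_0$.

By Lemma~\ref{lem:exact} again, every large integer is a sum of first return times to $Y$. So (A2) holds at $c_0$, and finitely many returning orbits suffice to verify it. These orbits miss $\partial Y$ by (A1), so they persist. Any small compact interval $\Omega$ centred at $c_0$ now has the required properties, with $c_0\in\mathcal P$.

For the second part, $\widehat Y$ contains no critical value of any iterate of $f$. Hence $f^n$ maps every component of $f^{-n}(\widehat Y)$ diffeomorphically onto $\widehat Y$, and Koebe's bounds hold uniformly on all components of all sets $f^{-n}(Y)$. By (A1), each such component is contained in $Y$ or disjoint from it. Thus the branches of $F$ and of its iterates are full and have uniformly bounded distortion. Applying the same bounds to $f^{\tau-i}$ gives \eqref{eq:GM}.

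There are at least two branches, for otherwise (A2) would give $f(Y)=Y$ and $q\in\overline Y$. By bounded distortion the branches of $F^n$ shrink exponentially, so some iterate of $F$ is uniformly expanding.
\end{proof}

From here to the end of Section~\ref{sec:tail} we fix an arbitrary $c_0\in\mathcal P$, and $m\ge1$ with $f_{c_0}^m(0)=q$. We consider parameters $c$ close to $c_0$. Constants may depend on $c_0$ and $\eta$, but not on $c$ or on the integers $j$ and $L$ introduced below. Write
\[
f^m(x)=H(x^2),\qquad H(t)=f^{m-1}(c+t).
\]
At $c_0$ the critical point is not periodic, so $H'_{c_0}(0)\ne0$. We regard $H$ as a diffeomorphism from a fixed neighbourhood of $0$ onto a neighbourhood of $q$.

\paragraph{Two intervals around the critical point.}
Let $\widehat V=(-\hat v,\hat v)$, and let $Z$ be the closure of $\widehat V\cup\widehat Y$. Choose $\hat v$ so small that the following holds at $c_0$. The closure of $\widehat V$ lies in the interior of $I$, and it misses the closure of $\widehat Y$, the orbit of $\partial Y$, the orbit of $f(0)$, and $\Gamma\setminus\{0\}$. Moreover its images under $\sigma^i$, $i\ge1$, miss $Z$.

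The points $\sigma^i(-q)$ tend to $q$ from both sides. So the equations $H(v^2)=\sigma^i(-q)$ have arbitrarily small solutions $v>0$. Fix one with $v<\hat v/100$, so small that $f^n([-v,v])$ misses $Z$ for $0<n\le m$. It has a continuation $v=v_c$, whose orbit lands on $q$ and misses $Z$ at all positive times. Put
\[
V=(-v,v),\qquad\Sigma=V\cup Y.
\]
For $c$ close to $c_0$, the sets $\sigma^i(\widehat V)$ with $i\ge1$ and $f^n(\overline V)$ with $0<n\le m$ still miss $Z$, and
\begin{equation}\label{eq:nice}
f^n(\partial\Sigma)\cap(\widehat V\cup Y)=\emptyset\qquad\text{for all }n\ge1.
\end{equation}

\paragraph{The central branch.}
The function $\xi(c)=f_c^m(0)-q_c$ is analytic on $(-\infty,\frac14)$ and does not vanish at $-1$. So its zero at $c_0$ has finite order, and $\xi$ has constant sign just to the right of $c_0$. For all large $j$ of one parity, the point $f_c^m(0)$ therefore crosses $\sigma_c^j(\widehat V)$ as $c$ increases from $c_0$. It does so at a distance from $c_0$ which is exponentially small in $j$. We consider only such $j$, and put
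\[
p=m+j,\qquad T=H^{-1}\bigl(\sigma^j(\widehat V)\bigr),\qquad h=f^j\circ H:T\to\widehat V.
\]
The map $h$ is a diffeomorphism. We assume that it is increasing. The other case is the mirror image, because $f$ is even and $V$, $\widehat V$ are symmetric.

Let $\Omega_j$ be a compact interval of parameters in this crossing on which $h(0)$ stays in $[0,v]$ and runs from one endpoint to the other. For $c\in\Omega_j$ define $0\le u<\hat u$ by $h(u^2)=v$ and $\hat u^2=\sup T$. Put
\[
U=(-u,u),\qquad g(x)=f^p(x)=h(x^2)\quad\text{for }|x|<\hat u.
\]
Note that $\hat u\to0$ as $j\to\infty$. For $x\in\overline U$ and $0\le i\le j$ we have $f^{m+i}(x)\in\sigma^{j-i}(\overline V)$. Hence
\begin{equation}\label{eq:loop}
f^i(x)\notin Z\ \text{ for }0<i<p,\qquad \sum_{i<p}|f^i(x)-q|\lesssim1\qquad(x\in\overline U).
\end{equation}

The next lemma lets us choose the length of the channel independently of $j$.

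\begin{lem}\label{lem:L}
For all large $j$ and every $L\ge2$ there is $c\in\Omega_j\cap\mathcal P$ for which the points $x_i=g^i(0)$ satisfy
\[
0=x_0<x_1<\dots<x_L=u<x_{L+1}=v.
\]
\end{lem}

\begin{proof}
For $x\ge0$ put $\tilde g(x)=g(\min\{x,u\})$. The function $\tilde g^L(0)-u$ is continuous on $\Omega_j$. It equals $-u<0$ where $h(0)=0$, and $v>0$ where $h(0)=v$. So it has a zero $c$. There the sequence $\tilde g^i(0)$ is non-decreasing. If two consecutive terms agreed, it would be constant from then on. Since $\tilde g(u)=v>u$, it increases strictly up to $i=L+1$. The critical orbit misses the closure of $\widehat Y$ until it reaches $v$, by \eqref{eq:loop}, and then follows the orbit of $v$. So $c\in\mathcal P$.
\end{proof}

\paragraph{Double inducing.}
From now on $c$ is given by Lemma~\ref{lem:L}. The sets
\[
\Delta_i=\{x:x_{L-i}<|x|<x_{L-i+1}\},\qquad 0\le i\le L,
\]
partition $V$ mod $0$. For $i\ge1$, $g^i$ maps each component of $\Delta_i$ diffeomorphically onto $(u,v)$. Put $\kappa=i$ on $\Delta_i$ and $\kappa=0$ on $Y$. Let $r$ be the first return time to $\Sigma$, which is finite almost everywhere by Lemma~\ref{lem:exp} below. In notation parallel to that of \cite{CLM23}, we define
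\[
G^+=g^\kappa,\qquad G^-=f^r,\qquad G=G^-\circ G^+:\Sigma\to\Sigma,
\]
where $g^0$ is the identity. Thus $G^+$ crosses the channel and $G^-$ returns from it. The two passages take the times
\[
R^+=p\kappa\qquad\text{and}\qquad R^-=r\circ G^+.
\]
By \eqref{eq:loop}, $G$ skips no visit of the $f$-orbit to $Y$.

\subsection{Partition Estimates}

The scale of the channel is $1/D$, where
\[
D=D(j)=\bigl|H'_{c_0}(0)\big/(\sigma_{c_0}^j)'(0)\bigr|.
\]
This number does not depend on $L$, and $\log D\approx p$. Put $\kappa_0=\log_2\log_2D\approx\log p$.

\begin{lem}\label{lem:part}
For all large $j$ and every $L\ge2$:
\begin{enumerate}
\item $|U|\lesssim D^{-1/2}$ and $|\Delta_L|\ge1/(4D)$;
\item the set $\Lambda=\{x\in V:\kappa(x)>\kappa_0\}$ satisfies $|\Lambda|\le8/D$;
\item $|\{x\in U:G^+(x)\in A\}|\lesssim D^2|A|^{1/2}$ for every measurable $A\subset(u,v)$.
\end{enumerate}
\end{lem}

\begin{proof}
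We have $h'(t)=H'_c(t)/(\sigma_c^j)'(h(t))$, and we compare this with $D$. First, $H_c'(t)/H'_{c_0}(0)\to1$ uniformly on $T$ as $j\to\infty$. Second, $\sigma_c^j$ has distortion at most $(50/49)^2$ on $\overline V$, by Koebe. Third,
\[
(\sigma_c^j)'(0)=\prod_{i=1}^j\frac1{2\sigma^i_c(0)}.
\]
The points $\sigma_c^i(0)$, $i\ge1$, stay away from $0$. Since $\sigma$ contracts near $q$, they lie within $O(|c-c_0|)$ of their values at $c_0$. As $j|c-c_0|\to0$, we get $(\sigma_c^j)'(0)/(\sigma_{c_0}^j)'(0)\to1$. So for large $j$ we have $D/2\le h'\le2D$ on $[0,u^2]$, and
\begin{equation}\label{eq:quad}
x_1+Dx^2/2\le g(x)\le x_1+2Dx^2\qquad(|x|\le u).
\end{equation}

Taking $x=u$ gives $Du^2/2\le v\le u+2Du^2$. Thus $u\approx D^{-1/2}$, and in particular $1/(4D)<u$. Moreover $g(x)>x$ on $[0,u]$, since otherwise the orbit of $0$ would stay in $[0,x]$. Taking $x=1/(4D)$ in \eqref{eq:quad} now gives $x_1>1/(8D)$. This proves item 1.

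Let $x\in V$ with $|x|\ge4/D$. The numbers $y_i=D|g^i(x)|/2$ satisfy $y_0\ge2$, and $y_{i+1}\ge y_i^2$ for $i<\kappa(x)$ by \eqref{eq:quad}. Hence $2^{2^{\kappa(x)}}\le y_{\kappa(x)}\le D$. This proves item 2.

The map $g$ is a diffeomorphism from $(0,\hat u)\subset(0,\hat v)$ onto $(x_1,\hat v)$. So for $1\le i<L$, the restriction of $g^i$ to each component of $\Delta_i$ extends to a diffeomorphism onto $(x_{L-1},\hat v)$. Since $|g'|\le4D$ on $U$, we have $u-x_{L-1}\ge(v-u)/(4D)$. By Koebe, the distortion of $g^i$ on each component of $\Delta_i$ is $O(D^2)$. The set $A'$ of points in $\Delta_1\cup\dots\cup\Delta_{L-1}$ sent into $A$ by $G^+$ therefore has measure $O(D^2|A|)$. The remaining points lie in $\Delta_L\cap g^{-1}(A')$, whose measure is at most $2(2|A'|/D)^{1/2}$. This proves item 3.
\end{proof}

\subsection{Expansion Estimates}

\begin{lem}\label{lem:exp}
There is $\theta\in(0,1)$ such that $|\{x\in\Sigma:r(x)>n\}|\lesssim\theta^n$, uniformly for $c$ in a neighbourhood of $c_0$.
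\end{lem}

\begin{proof}
We work in the invariant interval $X=[q-1,1-q]$, which satisfies $f(\partial X)\subset\partial X$. By Ma\~n\'e's theorem at $c_0$, there is $n'$ such that $|(f^{n'})'(x)|>2$ whenever $x,\dots,f^{n'-1}(x)$ lie in $X\setminus\frac12V$. By compactness this persists for $c$ near $c_0$.

The orbit of $\partial V$ cuts $X\setminus V$ into finitely many pieces whose lengths are bounded below. Each piece is mapped monotonically onto a union of pieces and possibly $V$. So the set of points avoiding $V$ at times $0,\dots,n$ consists, mod $0$, of intervals which $f^n$ maps onto pieces. The expansion makes the distortion of these maps uniformly bounded.

The expansion also forces some point of each piece to enter $\frac12V$ within a bounded time $n''$. Since $|f'|\le4$, a subinterval of definite length enters $V$ within that time. Thus a definite proportion of the set is lost every $n''$ steps, and its measure decays exponentially. If $r(x)>n$, then $f(x)$ avoids $V$ at times $0,\dots,n-1$. The inequality $|f^{-1}(A)|\le2|A|^{1/2}$ finishes the proof.
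\end{proof}

\subsection{Distortion Estimates}

The two passages need not have bounded distortion separately, but the branches of $G$ which end in $V$ do. For $x\in Y$ let $\ell(x)=\min\{i\ge0:G^{i+1}(x)\in Y\}$. This is the number of $G$-iterates in $V$ before the return to $Y$, so
\begin{equation}\label{eq:tausum}
\tau=\sum_{i=0}^{\ell}(R^++R^-)\circ G^i.
\end{equation}

\begin{lem}\label{lem:dist}
For $i\ge1$, the set $\{\ell\ge i\}$ is mod $0$ a disjoint union of intervals, which we call $i$-cylinders. On each of them the functions $R^\pm\circ G^k$, $k<i$, are constant, and $G^i$ is a diffeomorphism onto $V$ with distortion at most $2$.
\end{lem}

\begin{proof}
Let $y\in\Sigma\setminus\overline U$ and $r=r(y)$, and suppose that $f^r(y)\in V$. For $0\le k\le r$ let $W_k$ be the component of $f^{-(r-k)}(\widehat V)$ containing $f^k(y)$. By \eqref{eq:nice}, $W_k$ misses $\partial\Sigma$ for $k<r$. So $W_0\subset\Sigma$, while $W_1,\dots,W_{r-1}$ miss $\Sigma$.

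We claim that $W_0$ misses $U$. Points of $W_0$ avoid $\Sigma$ at times $1,\dots,r-1$ and lie in $\widehat V$ at time $r$. Points of $U$ avoid $\widehat V$ at times $1,\dots,p-1$ and lie in $V$ at time $p$. A common point would force $r=p$, and then $W_1=c+T$. This would give $y^2\in T$ and $h(y^2)<v$, so that $y\in U$, a contradiction.

Thus none of $W_0,\dots,W_{r-1}$ contains $0$, and $f^r:W_0\to\widehat V$ is a diffeomorphism. If $y=G^+(x)$ with $x\in U$, then $W_0\subset(u,v)$, so $W_0$ pulls back diffeomorphically into the component of $\Delta_{\kappa(x)}$ containing $x$.

It follows that almost every $x\in\Sigma$ with $G(x)\in V$ lies in an interval on which $R^\pm$ are constant and which $G$ maps onto $V$. This branch extends to a diffeomorphism from a subinterval of $\Sigma$ onto $\widehat V$. Two such branches coincide or are disjoint. Since $V\subset\widehat V$, their compositions also extend to diffeomorphisms onto $\widehat V$. Koebe bounds the distortion by $(50/49)^2<2$.
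\end{proof}

\section{Statistical Properties}\label{sec:stat}

In Section~\ref{sec:tail} we measure the effect of one channel on $\tau$. In Section~\ref{sec:choice} we add channels one after another and prove Proposition~\ref{prop:main}. Section~\ref{sec:obs} contains the proofs of Lemmas~\ref{lem:lower} and~\ref{lem:max}.

\subsection{Distribution and Tail Estimates}\label{sec:tail}

\begin{prop}\label{prop:step}
Let $c_0\in\mathcal P$ and let $\Theta$ be admissible. There is $C_0$ such that for every $\delta>0$ we can find $c\in\mathcal P$ with $|c-c_0|<\delta$, a number $\eps\in(0,\delta)$, and an integer $N\in[\Theta(\eps),2\Theta(\eps)]$, for which
\[
|E(N,\delta)|>\eps\qquad\text{and}\qquad|\tau>n|\le C_0e^{-2n^\eta}+200\,\eps^{\max\{1,\,n/(4N)\}}\quad\text{for all }n\ge0.
\]
\end{prop}

It is essential that the factor $200$ does not depend on $c_0$. The proof rests on three lemmas, the first of which identifies the right value of $\eps$.

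\begin{lem}\label{lem:visits}
There is $\zeta\in(0,1)$ such that, for large $j$, the set $\{\ell=i\}$ occupies a proportion at least $\zeta$ of every $i$-cylinder. Moreover, as $j\to\infty$, the integral $\int_Y\ell\,dx$ converges to a number $\Pi\in(0,\infty)$, uniformly in $L$.
\end{lem}

\begin{proof}
At $c_0$ some orbit goes from $V$ to $Y$, by Lemma~\ref{lem:exact}. Its last point in $V$ before it first reaches $Y$ is a point $x\ne0$ whose first return to $\Sigma$ lies in $Y$. By \eqref{eq:nice}, the orbit of $x$ misses $\partial\Sigma$ on the way. So for $c$ near $c_0$ the same is true on a fixed interval around $x$, and this interval misses $U$ for large $j$. With Lemma~\ref{lem:dist} this gives $\zeta$. In particular $|\ell\ge i|\lesssim(1-\zeta)^i$.

At $c_0$, almost every point of $Y$ returns to $\Sigma$ infinitely often and never hits $\partial\Sigma\cup\{0\}$. Fix such a point and $i\ge1$. For large $j$, its first $i$ returns to $\Sigma$ under $f_c$ fall in the same components of $\Sigma$ as at $c_0$. They also avoid $U$, so they are its first $i$ iterates under $G$. By dominated convergence $|\ell\ge i|$ has a limit for each $i$, and the geometric bound lets us sum these limits. The limit for $i=1$ is positive, by the first argument with $V$ and $Y$ exchanged.
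\end{proof}

We now fix the length of the channel by setting
\[
\eps=\frac{\Pi}{10D|V_{c_0}|},\qquad L=\lceil\Theta(\eps)/p\rceil,\qquad N=pL,\qquad M=|\log\eps|^{1/\eta}.
\]
This is not circular, because $\eps$ depends only on $j$. We have $|\log\eps|\approx p$. Since $\Theta$ is admissible, $M=o(N)$, and for large $j$ we have $L>\kappa_0\ge2$ and $\Theta(\eps)\le N\le2\Theta(\eps)$. In particular $\Delta_L\subset\Lambda$.

Let $\nu$ and $\nu'$ count the indices $1\le i\le\ell$ for which $G^i(x)$ lies in $\Lambda$ and in $\Delta_L$ respectively. The time not spent in passages which start in $\Lambda$ is
\[
\tau'=\sum_{i=0}^\ell R'\circ G^i,\qquad\text{where } R'=R^-+R^+1_{\Sigma\setminus\Lambda}.
\]
By \eqref{eq:tausum},
\begin{equation}\label{eq:split}
\tau'+N\nu'\le\tau\le\tau'+N\nu.
\end{equation}
The leading term comes from $\nu$ and $\nu'$.

\begin{lem}\label{lem:nu}
For large $j$ we have $|\nu>k|\le200\,\eps^{1+k/2}$ for all integers $k\ge0$, and $|\nu=\nu'=1|\ge\frac65\eps$.
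\end{lem}

\begin{proof}
Summing over all cylinders, and using Lemmas~\ref{lem:part}, \ref{lem:dist} and~\ref{lem:visits}, we get
\[
\int_Y\nu\le\frac{2|\Lambda|}{|V|}\int_Y\ell\le(160+o(1))\eps,
\qquad
\int_Y\nu'\ge\frac{|\Delta_L|}{2|V|}\int_Y\ell\ge\bigl(\tfrac54+o(1)\bigr)\eps.
\]
The first bound settles the case $k=0$.

For $k\ge1$, the set $\{\nu>k\}$ is covered by those $(i+1)$-cylinders, $i\ge1$, on which $G^i$ makes the $k$-th visit to $\Lambda$. These cylinders are disjoint and lie in $\{\nu>k-1\}$. In each of them, the proportion of points which visit $\Lambda$ again before returning to $Y$ is at most
\[
\sum_{s\ge0}(1-\zeta)^s\,\frac{2|\Lambda|}{|V|}\lesssim\eps.
\]
For large $j$ this is below $\eps^{1/2}$, and the first claim follows by induction. It implies $\int_{\{\nu\ge2\}}\nu=o(\eps)$. As $\nu'\le\nu$, we have $|\nu=\nu'=1|\ge\int_Y\nu'-\int_{\{\nu\ge2\}}\nu$, which gives the second claim.
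\end{proof}

The remaining time $\tau'$ is of lower order.

\begin{lem}\label{lem:short}
There is $C_0$ such that $|\tau'>t/2|\le C_0e^{-2t^\eta}$ for all large $j$ and all $t\ge0$.
\end{lem}

\begin{proof}
On $\Sigma\setminus U$ we have $R'=r$, which has an exponential tail by Lemma~\ref{lem:exp}. On $U$ we have $R'\le p\kappa_0+r\circ G^+$. So Lemmas~\ref{lem:part} and~\ref{lem:exp} give
\[
|\{x\in U:R'(x)>n\}|\lesssim\min\bigl\{D^{-1/2},\ D^2\theta^{(n-p\kappa_0)/2}\bigr\}.
\]
Recall that $\log D\approx p$ and $\kappa_0\approx\log p$. If $n\ge C_1p\log p$ with $C_1$ a large constant, the second entry is at most $\theta^{n/4}$. If $3\le n<C_1p\log p$, then $n/\log n\lesssim p$, and the first entry is at most $e^{-n/(C\log n)}$. Fixing $a\in(\eta,1)$, we conclude that $\int_\Sigma e^{(R')^a}dx\lesssim1$.

Put $w=e^{\lambda(R')^a}$ with $\lambda\in(0,1)$. By convexity $\int_\Sigma(w-1)\lesssim\lambda$. So we can choose $\lambda$, independently of $j$, with $2|V|^{-1}\int_V(w-1)\le\zeta/2$. By Lemma~\ref{lem:dist}, the mean of $w\circ G^i-1$ on any $i$-cylinder is then at most $\zeta/2$. For $i\ge1$ let
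\[
z_i=\int_{\{\ell\ge i\}}\prod_{k<i}w\circ G^k\,dx.
\]
The integrand is constant on $i$-cylinders. With Lemma~\ref{lem:visits} this gives
\[
z_1\lesssim1,\qquad z_{i+1}\le(1-\zeta/2)z_i,\qquad\int_{\{\ell=i\}}\prod_{k\le i}w\circ G^k\,dx\le2z_i.
\]
The function $t^a$ is subadditive, so $e^{\lambda(\tau')^a}\le\prod_{k\le\ell}w\circ G^k$. Therefore
\[
\int_Ye^{\lambda(\tau')^a}dx\le\int_Yw\,dx+2\sum_{i\ge1}z_i\lesssim1.
\]
Since $a>\eta$, Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
By \eqref{eq:split} and the last two lemmas,
\[
|\tau>n|\le|\tau'>n/2|+|\nu>n/(2N)|\le C_0e^{-2n^\eta}+200\,\eps^{1+\lfloor n/(2N)\rfloor/2}.
\]
The last exponent is at least $\max\{1,n/(4N)\}$, as required.

Next, $|\tau'>M|\le C_0\eps^2$. So the set $\{\nu=\nu'=1,\ \tau'\le M\}$ has measure greater than $\eps$ for large $j$. On this set $N\le\tau\le N+M$. The excursion consists of $L$ loops of length $p$ starting in $U$, and at most $M$ other steps. By \eqref{eq:loop},
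\[
\sum_{i<\tau}|f^i(x)-q|\lesssim L+M=o(N).
\]
So the set lies in $E(N,\delta)$ for large $j$. Finally, $c\to c_0$ and $\eps\to0$ as $j\to\infty$.
\end{proof}

\subsection{Choice of the Parameter}\label{sec:choice}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
For each $c\in\Omega$, only finitely many points hit $\partial Y$ before a given time. It follows that $c\mapsto|\tau>n|$ is continuous on $\Omega$. By Fatou's lemma it also follows that $c\mapsto|E(N,\delta)|$ is lower semicontinuous.

We construct parameters $c_k\in\mathcal P$, numbers $\eps_k\le\frac12$, integers $N_k\ge n_k$, and a constant $K$. We also construct nested compact intervals $Q_k\subset\Omega$ of length at most $1/k$, with $c_k$ in the interior of $Q_k$. We require \eqref{eq:scales} and the following properties:
\begin{enumerate}
\item[(a)] at $c_k$, we have $|\tau>n|<Ke^{-n^\eta}+200\sum_{i\le k}\eps_i^{\max\{1,\,n/(4N_i)\}}$ for all $n\ge0$;
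\item[(b)] $|E(N_k,1/k)|>\eps_k$ for every parameter in $Q_k$;
\item[(c)] $\sum_{i<k}\eps_i^{M_k/(4N_i)}\le\eps_k$.
\end{enumerate}
We obtain $c_k,\eps_k,N_k$ by applying Proposition~\ref{prop:step} to $c_{k-1}$ and $\Theta_k$ with a small $\delta<1/k$, starting from any $c_0\in\mathcal P$.

The bounds $N_k\ge n_k$ and \eqref{eq:scales} hold for small $\delta$, by admissibility. So does (c), because $M_k/|\log\eps_k|\to\infty$ as $\eps_k\to0$. For $k=1$, property (a) holds with $K=C_0+1$, and this fixes $K$. For $k>1$, let $C_0$ be the constant belonging to $c_{k-1}$. Then $C_0e^{-2n^\eta}<Ke^{-n^\eta}$ for all $n$ outside a finite set which does not depend on $\delta$. This gives (a) for those $n$. For $n$ in the finite set, the strict inequality (a) at $c_{k-1}$ persists at $c_k$ when $\delta$ is small. For small $\delta$ the parameter $c_k$ also lies in the interior of $Q_{k-1}$, and lower semicontinuity provides an interval $Q_k$ satisfying (b).

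Let $c$ be the common point of the intervals $Q_k$. Since $c_k\to c$ and $\widehat Y$ is open, the critical orbit of $f_c$ misses $\widehat Y$. Letting $k\to\infty$ in (a), for fixed $n$, gives \eqref{eq:tail}. Property (b) gives $|E_k|\ge\eps_k$. Finally, take $n=M_k$ in \eqref{eq:tail}. The first term is at most $\eps_k$. The terms with index $i<k$ add up to at most $\eps_k$ by (c), and the others add up to at most $2\eps_k$. This proves \eqref{eq:match}.
\end{proof}

\subsection{Estimates for the observables}\label{sec:obs}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
We may assume that $\int\varphi\,d\mu=0$ and $\varphi(q)=1$. Write $\eps=\eps_k$ and $N=N_k$, and consider
\[
A=\Bigl\{x\in I:\ N/2\le\tau(x)<2N,\ \ \sum_{i<\tau(x)}|f^i(x)-q|<N/k\Bigr\}.
\]
Let $y\in Y$. Both $\tau$ and the sum in this definition are non-increasing along the excursion of $y$. So the times $0\le i<\tau(y)$ with $f^i(y)\in A$ form an interval of at most $2N$ integers. For $k\ge3$ this interval is empty unless $\tau(y)>M_k$. It has at least $N/2$ elements if $y\in E_k$. From \eqref{eq:mu} and \eqref{eq:match} we obtain
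\[
\mu(A)\approx\eps N,\qquad\int_A|x-q|\,d\mu\lesssim\eps N/k,\qquad\mu\bigl(A\setminus f^{-1}(A)\bigr)\lesssim\eps.
\]
The first two estimates and the continuity of $\varphi$ give $\int_A\varphi\,d\mu=(1+o(1))\mu(A)$. The third and the invariance of $\mu$ give $\mu(A\triangle f^{-n}(A))\lesssim n\eps$. Hence
\[
\Cor_n(\varphi)\ge\int_{f^{-n}(A)}\varphi\,d\mu\ge(1+o(1))\mu(A)-Cn\eps,
\]
which is the first claim for small $b$.

Now let $n=\lfloor N/2\rfloor$. For $y\in E_k$ and $0\le i\le N/2$ we have $S_n\varphi(f^i(y))=n+o(N)$. By \eqref{eq:mu},
\[
n^2\eps N\lesssim\int(S_n\varphi)^2d\mu\le2n\sum_{i<n}\Cor_i(\varphi,\varphi),
\]
which is the second claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:max}]
We use Gordin's martingale method \cite{Gor69}. Let $\mathcal L$ be the transfer operator of $(F,\hat\mu)$, and put $\widetilde\Psi=\Psi-\int\Psi\,d\hat\mu$. By \eqref{eq:GM}, a branch $\omega$ contributes to $\mathcal L\Psi$ a function of $\alpha$-H\"older norm $O(K\tau(\omega)|\omega|)$. So $\mathcal L\widetilde\Psi$ has H\"older norm $O(K\bar\tau)$.

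The operator $\mathcal L$ has a spectral gap on H\"older functions. Hence $\chi=\sum_{i\ge1}\mathcal L^i\widetilde\Psi$ is bounded by a constant depending only on $F$, $K$ and $\alpha$. The function $\Xi=\widetilde\Psi+\chi-\chi\circ F$ satisfies $\mathcal L\Xi=0$, so $(\Xi\circ F^i)_{i\ge0}$ is a sequence of reverse martingale differences. The inequalities of Doob and Burkholder give
\[
\Bigl\|\max_{j\le n}|\Xi_n-\Xi_j|\Bigr\|_{L^s}\lesssim n^{1/s}\|\Xi\|_{L^s}.
\]
The same bound, doubled, holds for $\max_{j\le n}|\Xi_j|$. Since $|\widetilde\Psi_j-\Xi_j|\le2\|\chi\|_\infty$, the lemma follows.
\end{proof}

\end{document}
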